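\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}\newcommand{\NN}{\mathbb N}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
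\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fL}{\mathfrak L}\newcommand{\fI}{\mathfrak I}\newcommand{\fP}{\mathfrak P}
\newcommand{\fo}{\mathfrak o}
\newcommand{\sG}{\mathsf G}\newcommand{\sB}{\mathsf B}\newcommand{\sT}{\mathsf T}
\newcommand{\sC}{\mathsf C}\newcommand{\tC}{\widetilde{\mathsf C}}\newcommand{\sZ}{\mathsf Z}
\newcommand{\Sh}{\mathsf{Sh}}\newcommand{\Coh}{\mathsf{Coh}}\newcommand{\QCoh}{\mathsf{QCoh}}
\newcommand{\IndCoh}{\mathsf{IndCoh}}\newcommand{\Ind}{\mathsf{Ind}}\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Mod}{\mathsf{Mod}}\newcommand{\Sing}{\mathsf{Sing}}\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}

\title{Betti Godement--Jacquet theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

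\begin{document}

\begin{abstract}
The Betti version of Tate's thesis, due to Gammage and Hilburn, describes constructible sheaves on $\CC((t))$ in spectral terms. We extend it to matrices of every size. Sheaves on the loop space of $n\times n$ matrices which are constructible along Iwahori orbits, with arbitrary monodromy, are equivalent to ind-coherent sheaves on the stack of rank $n$ local systems on the circle with two flat flags and a flat section. The equivalence respects both actions of the affine Hecke category. For rectangular matrices we obtain an explicit microlocalization of the same category.
\end{abstract}

\maketitle

\section{Introduction}

Let $M_{m,n}$ be the space of $m\times n$ matrices and $\fL M_{m,n}=M_{m,n}(\CC((t)))$ its algebraic loop space. Let $\cS$ be its stratification by the orbits of the Iwahori subgroups of $GL_m$ and $GL_n$, acting on the left and right. We write $\Sh_\cS(\fL M_{m,n})$ for the category of sheaves which are locally constant along these orbits, with no restriction on rank or monodromy. On the dual side, let $V$ be an $n$-dimensional vector space with flag variety $\Fl$, let $\sG=GL(V)$, and put
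\[
Y=(\Fl\times\Fl\times V)/\sG .
\]
The Betti loop space $\cL Y=\mathsf{Maps}(S^1,Y)$ classifies tuples $(g,F,F',v)$ in which $g\in\sG$ fixes the flags $F,F'$ and the vector $v$.

\begin{mainthm}[``Betti Godement--Jacquet'']\label{thm:A}
For every $n\geq1$ there is an equivalence
\begin{equation}\label{eq:main}
\Sh_\cS(\fL M_{n,n})\simeq\IndCoh(\cL Y).
\end{equation}
It is an equivalence of bimodule categories over the universal affine Hecke category
\begin{equation}\label{eq:hecke}
\cH:=\Sh_\cS(\fL GL_n)\simeq\IndCoh\bigl(\cL((\Fl\times\Fl)/\sG)\bigr),
\end{equation}
which acts on each side of \eqref{eq:main} by left and right convolution.
\end{mainthm}

Here \eqref{eq:hecke} is the equivalence of Dhillon and Taylor \cite{DT1,DT2}, normalized as in \S\ref{sec:hecke}. For $n=1$ we have $Y=\CC/\CC^\times$, the strata are the level sets of the valuation, and \eqref{eq:hecke} is Betti class field theory. This case is the main theorem of Gammage and Hilburn \cite{GH}, whose de Rham counterpart is due to Hilburn and Raskin \cite{HR}. The passage from $n=1$ to general $n$ is the geometric form of the passage from Tate's thesis to the zeta integrals of Godement and Jacquet \cite{GJ}.

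\subsection{Rectangular matrices}
To describe the other matrix spaces we use the singular support of coherent sheaves \cite{AG}. A point of $\Sing(\cL Y)$ is a point $(g,F,F',v)$ of $\cL Y$ together with a $g$-invariant covector on $Y$. Such a covector is a $g$-invariant triple $(\eta,\eta',\xi)\in\mathrm{End}(V)^2\times V^*$ satisfying
\[
\eta F_i\subset F_{i-1},\qquad \eta'F'_i\subset F'_{i-1},\qquad \eta+\eta'+v\otimes\xi=0 .
\]
For $m\leq n$, consider the section
\[
\sigma_m=v\wedge\eta v\wedge\dots\wedge\eta^{n-m-1}v\ \in\ \det(V/F_m),
\]
with $\sigma_n=1$. Let $\Coh_{\{\sigma_m=0\}}(\cL Y)$ consist of the coherent complexes on whose singular support $\sigma_m$ vanishes.

\begin{mainthm}\label{thm:B}
For all $1\leq m\leq n$ there is an equivalence
\[
\Sh_\cS(\fL M_{m,n})\simeq\Ind\bigl(\Coh(\cL Y)/\Coh_{\{\sigma_m=0\}}(\cL Y)\bigr).
\]
It respects the right action of $\cH$, up to the shift $[2(n-m)d]$ on the $d$th component of $\fL GL_n$. In particular, writing $B_k\subset GL_k$ for a Borel subgroup,
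\[
\Sh_\cS(\fL M_{n-1,n})\simeq\IndCoh\bigl(\cL(B_{n-1}\backslash GL_n/B_n)\bigr).
\]
\end{mainthm}

By transposition, this covers matrices of all sizes.

\subsection{Categorical traces}
In \cite{GH}, the case $n=1$ is used to realize sheaves on $\fL\CC$ as the trace of a 2-category. The stack $Y$ has finitely many orbits $\fo$, and in \S\ref{sec:spectral} we construct resolutions $X_\fo\to Y$ of their closures. Put $X=\bigsqcup X_\fo$ and, following \cite{GHM,GH}, let $2\IndCoh(Y)$ be the 2-category of module categories for $\IndCoh(X\times_YX)$.

\begin{maincor}\label{cor:C}
There is an equivalence $\Tr(2\IndCoh(Y))\simeq\Sh_\cS(\fL M_{n,n})$.
\end{maincor}

One expects 3d mirror symmetry to identify $2\IndCoh(Y)$ with perverse schobers on $M_{n,n}$, stratified by $B_n\times B_n$-orbits. Corollary \ref{cor:C} is what the trace conjecture of \cite{GH} then predicts. We do not construct this 2-category of schobers, so we do not prove the conjecture itself. We also do not treat equivariance for loop rotation, or the spectral description of the left Hecke action in Theorem \ref{thm:B} when $m<n$.

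\subsection{Further remarks}
The spaces $M_{n,n}$ and $\sG\times V$ are dual in the relative Langlands program \cite{BZSV}, and Theorem \ref{thm:A} is a tamely ramified Betti form of the local conjecture for this pair. For the unramified category of matrix spaces, see \cite{Fu}. Iwahori-level conjectures have been proposed by Finkelberg--Ginzburg--Travkin \cite{FGT} and by Devalapurkar. Assuming the unramified conjecture, Lin--Pham--Yu \cite{LPY} prove Devalapurkar's version, which describes a full subcategory of the Iwahori-equivariant category. Farang-Hariri \cite{FH1,FH2} studied Iwahori-equivariant sheaves on $\fL M_{m,n}$ and proposed a spectral description of their Grothendieck group. Travkin--Yang \cite{TY} treat the Iwahori Gaiotto conjecture, in which the roles are reversed and $GL_n\times\CC^n$ is on the automorphic side. Our theorems describe the whole category, for all monodromies at once. To our knowledge, \eqref{eq:main} was previously known only for $n=1$.

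The proof in \cite{GH} presents the exit-path category by a quiver, which is not available for $n>1$. We instead restrict along the inclusion $j$ of the invertible matrices. The resulting monad $j^!j_!$ is a central algebra in $\cH$, categorifying the standard local $L$-factor. Using the description of the center of $\cH$ by Ben-Zvi--Nadler--Preygel \cite{BNP}, we identify it with the algebra of functions on $\cL(V/\sG)$. We then match $n+1$ generators on the two sides.

Two of our devices are borrowed. Detecting Wakimoto filtrations by convolving with a very dominant object is due to Arkhipov--Bezrukavnikov \cite{AB}. Proving full faithfulness by showing that an error term is infinitely connective follows the pattern of \cite{Bez,DT2}.

\subsection{Categorical conventions}
Categories are stable and $\CC$-linear, functors and $\Hom$ are derived, and a superscript $c$ denotes compact objects. Automorphic sheaves are complexes of sheaves in the analytic topology. On the spectral side, ``sheaf'' in the proofs means a complex concentrated in degree $0$. We say that some objects \emph{generate} an $\cH^c$-bimodule if no proper thick subcategory stable under both actions contains them.

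\section{Proof of Theorem \ref{thm:A}}

We define the automorphic category in \S\ref{sec:sheaves} and state our two main external inputs in \S\ref{sec:hecke}. In \S\ref{sec:automorphic} and \S\ref{sec:spectral} we embed the compact objects on each side into modules over a monad on $\cH$, and find generators. We compare the monads in \S\ref{sec:monad} and the generators in \S\ref{sec:equivalence}.

\subsection{Sheaves on the loop space}\label{sec:sheaves}
Put $K=\CC((t))$, $O=\CC[[t]]$, $M=M_{n,n}$ and $G=GL_n$. Let $T,U\subset G$ be the diagonal and upper unitriangular subgroups. Let $\fI\subset M(O)$ consist of the matrices which are upper triangular modulo $t$. Let $a_1,\dots,a_n$ be the constant terms of the diagonal entries, and $\fP\subset\fI$ their common kernel. The Iwahori subgroup is $I=\fI^\times$, with prounipotent radical $I^+=1+\fP$.

We identify the extended affine Weyl group $\widetilde W$ with the monomial matrices whose nonzero entries are powers of $t$, and write $\ell$ for its length function. The \emph{degree} of a matrix is the valuation of its determinant. Finally, $R=\CC[\pi_1T]=\CC[y_1^\pm,\dots,y_n^\pm]$.

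Consider the vector spaces $M_a^b=t^aM(O)/t^bM(O)$. Both $*$-pullback along the projections and pushforward along the inclusions among them are fully faithful. We call an object of the union of their sheaf categories a \emph{cylinder sheaf}. Any cofinal system of lattices gives the same notion, so $G(K)\times G(K)$ acts on cylinder sheaves by translation.

The group $I\times I$ acts on $M_a^b$ through a connected solvable group. Every point lifts to $G(K)=\bigsqcup_w IwI$, so there are finitely many orbits. They form a Whitney stratification, and each has the homotopy type of a torus. The \emph{standard object} of an orbit is the extension by zero of its universal local system, placed in degree $0$. It corepresents a shifted costalk, so the standard objects are compact generators of $\Sh_\cS(M_a^b)$. An object is compact exactly when the total cohomology of each stalk is finitely generated over $\CC[\pi_1(T\times T)]$, so the transition functors preserve compactness. We define
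\[
\cM=\Sh_\cS(\fL M):=\varinjlim_{a,b}\Sh_\cS(M_a^b),
\]
the colimit being taken in presentable categories, and likewise for $M_{m,n}$. The definition in \cite{GH} uses $!$-pullbacks, which differ from ours by shifts and give an equivalent category.

\subsection{The affine Hecke category}\label{sec:hecke}
Let $\cH=\bigoplus_d\cH_d$ be the category of sheaves on $G(K)/I^+$ which are locally constant along $I$-orbits, graded by degree. It acts on itself and on $\cM$ by $\cK*E=\mathrm{act}_!(\cK\widetilde\boxtimes E)[2n]$, and similarly on the right.

Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of the universal local system on $IwI/I^+$, based at $w$ and placed in degree $0$. The unit is $\one=\Delta_1$, and $\Delta_w$ is invertible with inverse $\nabla_{w^{-1}}[2\ell(w)]$; see \cite{DT1}. Let $U_w\subset I^+$ be the usual $\ell(w)$-dimensional subgroup with $U_w\xrightarrow{\sim}IwI/I$. Then $\Delta_w*E=\mathrm{act}_!(\CC_{U_w}\boxtimes wE)$. Hence, for any $U_w$-equivariant cylinder sheaf $E'$,
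\begin{equation}\label{eq:average}
\Hom(\Delta_w*E,E')=\Hom(wE,E')[2\ell(w)].
\end{equation}

On the dual side, fix a maximal torus and a Borel subgroup $\sT\subset\sB\subset\sG$, and put
\[
p:\tC=\sB/\sB\longrightarrow\sC=\sG/\sG,\qquad
\sZ=\tC\times_\sC\tC=\cL((\Fl\times\Fl)/\sG).
\]
For $\lambda\in\ZZ^n$, let $\cO(\lambda)=\bigotimes_i(F_i/F_{i-1})^{-\lambda_i}$. Write $e_i$ for the standard basis of $\ZZ^n$. We regard $y_i$ as the function on $\tC$ by which $g$ acts on $\cO(e_i)$. Sheaves on $\tC$ are regarded as sheaves on $\sZ$ through the diagonal. We call $\lambda$ dominant if it is weakly decreasing, and abbreviate $t^\lambda$ to $\lambda$ in subscripts and lengths.

\begin{theorem}[\cite{DT1,DT2}]\label{thm:DT}
There is a monoidal equivalence $\cH\simeq\IndCoh(\sZ)$. It induces the identity of $R$ on endomorphisms of the unit, and sends $\nabla_\lambda[\ell(\lambda)]$ to $\cO(\lambda)$ for dominant $\lambda$.
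\end{theorem}

We normalize this equivalence in two ways. First, shifting $\cH_d$ by $[-(n+1)d]$ is a monoidal autoequivalence. After composing with it, the object $W_\lambda\in\cH$ corresponding to $\cO(\lambda)$ is
\begin{equation}\label{eq:wakimoto}
W_\lambda=
\begin{cases}
\nabla_\lambda[-2s(\lambda)]&\lambda\text{ dominant},\\
\Delta_\lambda[2\ell(\lambda)-2s(\lambda)]&\lambda\text{ antidominant},
\end{cases}
\qquad s(\lambda):=\sum_i i\lambda_i .
\end{equation}
In particular, $W_{e_n}=\Delta_{e_n}[-2]$.

Second, let $\theta\in\RR$ act on $G(K)$ by $t\mapsto e^{2\pi i\theta}t$. Since $\RR$ is contractible and preserves the double cosets, $\cH$ is unchanged if we replace $(G(K),I^+)$ by $(G(K)\rtimes\RR,I^+\rtimes\RR)$. The automorphism $(g,\theta)\mapsto(g,\theta+\deg g)$ of this pair acts trivially on the coset space. It therefore gives a monoidal autoequivalence $\alpha$ of $\cH$ whose underlying functor is the identity. On $\cK*\cK'$ with $\cK\in\cH_d$, its monoidal constraint is
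\begin{equation}\label{eq:alpha}
\mathrm{id}_\cK*\mathrm{rot}_{\cK'}^{\,d},
\end{equation}
where $\mathrm{rot}$ is the monodromy of loop rotation. This monodromy acts on $W_\lambda$ by $y^{\pm\lambda}$, with a fixed sign depending on orientations. In \S\ref{sec:monad} we will compose our equivalence with a power of $\alpha$; the result is \eqref{eq:hecke}. Everything before that point holds for any power.

The \emph{center} of $\cH^c$ is its category of bimodule endofunctors. The loop space $\cL\sC$ classifies commuting pairs $(g,h)$. Let $q:\cL\sC\to\sC$ be the affine map forgetting $h$, and $\epsilon:\sC\to\cL\sC$ the closed embedding $h=1$.

\begin{theorem}[{\cite[Theorem 1.2.10]{BNP}}]\label{thm:center}
The center of $\Coh(\sZ)$ is monoidally equivalent to the category of $\cF\in\Coh(\cL\sC)$ with $q_*\cF$ coherent, under convolution of loops. The value on the unit of the functor attached to $\cF$ is the pull-push of $\cF$ along
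\[
\cL\sC\longleftarrow\cL\sC\times_\sC\tC\longrightarrow\sZ,
\]
where the second map is $(g,h,F)\mapsto(g,F,hF)$.
\end{theorem}

We record what this construction gives. The functors $q_*$ and $\epsilon_*$ are monoidal, and $\epsilon_*$ corresponds to the action of $\Perf(\sC)$ by tensor product. If $A\in\Coh(\sZ)$ is the value of $\cF$ on the unit, then $\mathrm{pr}_{1*}A=p^*q_*\cF$ by base change. The half-braiding of $A$ with $W_\mu$ is induced by $h:\cO(\mu)_F\xrightarrow{\sim}\cO(\mu)_{hF}$.

\subsection{The automorphic category}\label{sec:automorphic}
The matrices of degree $d$ in $t^aM(O)$ form a finite union of double cosets, pulled back from a locally closed subset of some $M_a^b$. Extension by zero along $j:G(K)\to M(K)$ thus defines a functor $j_!:\cH\to\cM$ which preserves compactness. It is a bimodule functor by base change. Its continuous right adjoint $j^!$ is also a bimodule functor, because $\cH$ is generated by invertible objects. We obtain a monad and a bimodule functor
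\[
\cT=j^!j_!,\qquad\Phi:\cM\to\Mod_\cT(\cH).
\]

\begin{proposition}\label{prop:ff}
The functor $\Phi$ is fully faithful on $\cM^c$.
\end{proposition}

\begin{proof}
Let $E,E'$ be compact. We may assume that $E$ is standard and, after translating by a power of $t$, that it is supported on $M(O)$. Let $Z_d\subset M(O)$ be the closed locus of degree at least $d$, and let $E_{<d}\to E\to E_{\geq d}$ be the associated triangle.

The object $E_{<d}$ lies in the thick subcategory generated by the image of $j_!$. Since $\Phi j_!$ is the free module functor, $\Hom(E_{<d},E')=\Hom(\Phi E_{<d},\Phi E')$. Moreover $j^!E_{\geq d}$ has no components of degree less than $d$, so $\Phi E=\varinjlim\Phi E_{<d}$. It remains to prove that $\varprojlim\Hom(E_{\geq d},E')=0$.

By Smith normal form, each matrix in $Z_{d+1}$ is a limit of matrices of degree $d$ in $M(O)$. Thus $Z_d$ has codimension at least $d$. Now $\Hom(E_{\geq d},E')$ is the cohomology with supports in $Z_d$ of a fixed bounded-below locally constant complex on the preimage of the orbit of $E$. This preimage is smooth and of fixed finite codimension. The complex $\Hom(E_{\geq d},E')$ therefore lies in cohomological degrees at least $2d-c$, with $c$ independent of $d$, and the limit vanishes.
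\end{proof}

Let $L$ be the universal local system on $\CC^\times$, and let $L_!,L_*$ be its two extensions to $\CC$. Since $\Gamma(\CC^\times,L)=\CC[-1]$, the stalk of $L_*$ at $0$ is $\CC[-1]$, and the costalk of $L_!$ at $0$ is $\CC[-2]$.

\begin{definition}
For $0\leq r\leq n$, let $J_r\in\cM^c$ be the pullback of $L_!^{\boxtimes r}\boxtimes L_*^{\boxtimes(n-r)}$ along $(a_1,\dots,a_n):\fI\to\CC^n$, extended by zero. Thus $J_n=j_!\one$, and there are natural maps $J_n\to J_r$.
\end{definition}

\begin{proposition}\label{prop:Agen}
The objects $J_0,\dots,J_n$ generate the bimodule $\cM^c$.
\end{proposition}

\begin{proof}
Let $\cM'$ be the sub-bimodule they generate. Translation by $t$ is a convolution, so it suffices to show that $\cM'$ contains the standard objects of the orbits in $M(K)/tM(O)$. Each such orbit contains a matrix $u$ with at most one nonzero entry in each row and column, these entries being nonpositive powers of $t$. Write $S_u=I(u+tM(O))I$, and $\Delta(u)$ for the standard object. We first show that whether $\Delta(u)$ lies in $\cM'$ depends only on the rank of $u$.

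Let $w$ be a simple transposition, with root subgroups $U_+$ and $U_-$. One of $U_\pm u$ lies in $uI^+$. Indeed, if one of the two rows involved is zero, then one of $U_\pm$ fixes $u$. Otherwise the two kinds of row operation become column operations by opposite affine root subgroups, one of which lies in $I^+$. After exchanging $u$ and $wu$ if necessary, we may assume $U_+u\subset uI^+$. Since $I=(I\cap wIw)U_+$, we get $wS_u\subset S_{wu}$. The subset
\[
\{Ig: gu\in S_u\}\subset I\backslash(I\cup IwI)=\mathbb P^1
\]
is $U_+$-stable, so it is either $\mathbb P^1$ or the base point. In the first case $S_{wu}=S_u$. In the second, $IwI\times^IS_u\to S_{wu}$ is an isomorphism, and $\Delta_w*\Delta(u)=\Delta(wu)$. So we may permute the rows of $u$, and likewise its columns.

Next, let $\Pi\in\widetilde W$ be the element which moves the last row to the top and multiplies it by $t^{-1}$. It normalizes $I$. Taking Schur complements shows that $S_u=I(u+tM_u(O))I$, where $M_u$ consists of the matrices supported on the intersection of the zero rows and zero columns of $u$. If the last row of $u$ is nonzero, it follows that $\Pi S_u=S_{\Pi u}$, so $\Delta_\Pi*\Delta(u)=\Delta(\Pi u)$. These moves connect every $u$ of rank $r$ to $u_r=\mathrm{diag}(1^r,0^{n-r})$.

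Finally, view $J_r$ as a sheaf on $M(\CC)=M_0^1$. Its stalks vanish at matrices of rank less than $r$, and its restriction to the matrices of rank $r$ is $\Delta(u_r)[r-n]$. Descending induction on $r$ gives $\Delta(u_r)\in\cM'$.
\end{proof}

We now compute the restrictions $j^!J_r$, viewed as objects of $\IndCoh(\sZ)$.

\begin{definition}
For $\lambda\in\NN^n$, put $R_\lambda=R/(y_i-1:\lambda_i>0)$ and $\cE_\lambda=\cO(\lambda)\otimes_RR_\lambda$. Let $\Sigma(r,d)$ be the set of $\lambda\in\NN^r\times\{0\}^{n-r}$ with $\sum\lambda_i=d$. A sheaf on $\tC$ or $\sZ$ has \emph{type} $(r,d)$ if it has a finite filtration whose subquotients are the $\cE_\lambda$ for $\lambda\in\Sigma(r,d)$, each occurring once.
\end{definition}

\begin{proposition}\label{prop:filtration}
The degree $d$ component of $j^!J_r$ is a sheaf of type $(r,d)$, and the map $j^!J_n\to j^!J_r$ is surjective. For $r=n$, the filtration can be chosen to begin with the subsheaf $\cE_{de_n}$.
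\end{proposition}

\begin{proof}
Fix $d$, and choose $\nu$ with $\nu_1\ll\dots\ll\nu_n$. The object $W_{-\nu}*(j^!J_r)_d$ is supported on finitely many orbits. Filtering by support, in order of increasing length, gives graded pieces $\nabla_z\otimes_R\Hom(\Delta_z,W_{-\nu}*j^!J_r)$. Write $z=t^{-\nu}w$, where $w$ has degree $d$. By \eqref{eq:average} and \eqref{eq:wakimoto},
\[
\Hom(\Delta_z,W_{-\nu}*j^!J_r)=H_w[2s(\nu)],\qquad H_w:=\Hom(t^\nu j_!\Delta_z,J_r).
\]
We claim that
\begin{equation}\label{eq:Hw}
H_w=\begin{cases}R_\lambda[-2s(\lambda)]&\text{if }w=t^\lambda\text{ with }\lambda\in\Sigma(r,d),\\0&\text{otherwise.}\end{cases}
\end{equation}
Granting this, the graded pieces are $W_{\lambda-\nu}\otimes_RR_\lambda$, and convolution with $W_\nu$ gives the required filtration. Among $\lambda\in\Sigma(n,d)$, the length of $t^{\lambda-\nu}$ is smallest for $\lambda=de_n$.

The sheaf $t^\nu j_!\Delta_z$ is extended by zero from $\Omega=t^\nu It^{-\nu}wI$. A cocharacter of the product of $T$ with the loop rotation torus contracts $\Omega/I$ to $wI/I$, and this product preserves the closed set $\fI$. So $\Omega$ misses $\fI$, and $H_w=0$, unless $w\in\fI$. This leaves a finite set of $w$ which does not depend on $\nu$. We take $\nu$ deep relative to all of them.

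Put $U^\nu=t^\nu U(O)t^{-\nu}$. By the Iwahori factorization, $\Omega=\Omega^+\times T$, where $\Omega^+=U^\nu wI^+$. Since $J_r$ is locally constant along the right $T$-orbits, $H_w=\Hom(\CC_{\Omega^+},J_r)[2n]$.

We compute in the vector space $t^\nu M_{-b}^b$ for $b\gg0$, on which $U^\nu\times I^+$ acts through a unipotent algebraic group $U_1\times U_2$. Let $Q$ be the image of $U^\nu w$. The orbit maps $U_1\times U_2\to\Omega^+$ and $U_1\to Q$ are bundles of affine spaces, and $J_r$ is $U_2$-equivariant. Hence the dualizing complexes of $\Omega^+$ and $Q$, extended by zero, have the same maps to $J_r$. Thus
\begin{equation}\label{eq:slice}
H_w=\Hom(\CC_Q,J_r)[2n+2\dim\Omega^+-2\dim Q].
\end{equation}

Use the Laurent coefficients of the matrix entries as coordinates. Then $Q$ is a product of lines and points, and $J_r$ is an external product. So $\Hom(\CC_Q,J_r)$ is a tensor product of entries of the following table, in which rows are factors of $Q$ and columns are factors of $J_r$:
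\[
\begin{array}{c|cccc}
&\delta_0&\text{constant}&L_!&L_*\\\hline
\text{line}&\CC&\CC&0&\CC[-1]\\
\{0\}&\CC&\CC[-2]&\CC[-2]&0\\
\{1\}&0&\CC[-2]&\CC[y^\pm][-2]&\CC[y^\pm][-2]
\end{array}
\]

Let $\bar w(i)$ be the row of the nonzero entry in column $i$ of $w$. On $Q$, the coordinate $a_i$ is free if $\bar w(i)>i$ and is zero if $\bar w(i)<i$. Suppose $\bar w\neq1$, and let $i_0<i_1$ be the smallest and largest indices that it moves. Then $a_{i_0}$ is free and $a_{i_1}=0$. Either $i_0\leq r$ or $i_1>r$, and in both cases a factor vanishes.

Now let $w=t^\lambda$ with $\lambda\in\NN^n$. A factor vanishes if $\lambda_i>0$ for some $i>r$. Otherwise the table gives $R_\lambda[-2c]$, where $c$ is the number of coordinates of $\fI$ on or below the diagonal. The $R$-module structure is obtained by moving $w$ through $wT$. The tangent space to $\Omega^+$ at $w$ is the sum of $t^\lambda\fP$ and the tangent space to $Q$. So $\dim\Omega^+-\dim Q$ is the number of coordinates of $t^\lambda\fP$ on or below the diagonal. As row $i$ has $i$ such entries, this number is $c-n-s(\lambda)$. Substitution in \eqref{eq:slice} proves \eqref{eq:Hw}.

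For $\lambda\in\Sigma(r,d)$, the table also shows that $J_n\to J_r$ induces an isomorphism on $H_{t^\lambda}$. Hence $j^!J_n\to j^!J_r$ is surjective on graded pieces, and so is surjective.
\end{proof}

Write $A=\cT(\one)=j^!J_n=\bigoplus_{d\geq0}A_d$. It is an algebra in $\cH$, with half-braiding $\cK*A\simeq\cT(\cK)\simeq A*\cK$. We need to know these structures only along the ray $\NN e_n$, where they reduce to the rank one geometry of \cite{GH}.

\begin{lemma}\label{lem:x}
Put $W=W_{e_n}$. There is a morphism $x:W\to A_1$ with the following properties.
\begin{enumerate}
\item For each $d\geq1$, the power $x^d$ generates the $R$-module $H^0\Hom(W^{*d},A_d)$.
\item The half-braiding $W*A_1\simeq A_1*W$ carries $W*x$ to $x*W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_d$ be the standard object of $t^dO^\times\subset O$. The $!$-restriction of $P_0$ to $tO$ is $\CC_{tO}[-2]$, so $\Hom(P_d,P_0)=\CC[-2d]$ for $d\geq1$. Let $x_0$ be the composite $P_1[-2]\to\CC_{tO}[-2]\to P_0$, where the first map is the augmentation. The augmentation from $L_!$ to the constant sheaf is an isomorphism on costalks at $0$. Thus composition with $x_0$ is an isomorphism $\Hom(P_d,P_1[-2])\to\Hom(P_d,P_0)$ for $d\geq2$. By induction, the composite of the translates $x_0,tx_0,\dots,t^{d-1}x_0$ is nonzero.

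Let $N\subset\fI$ be the open set where $a_1\cdots a_{n-1}\neq0$, and consider
\[
\chi:N\to(\CC^\times)^{n-1}\times O,\qquad g\mapsto\Bigl(a_1,\dots,a_{n-1},\frac{\det g}{a_1\cdots a_{n-1}}\Bigr).
\]
On $N$, the determinant can replace the last matrix entry as a coordinate. So modulo any power of $t$, the map $\chi$ is a trivial bundle of affine spaces. For a compact sheaf $E$ on $O$, let $\Xi(E)$ be the extension by zero of $\chi^*(L^{\boxtimes(n-1)}\boxtimes E)$. Then
\[
\Hom(\Xi E,\Xi E')=\CC[y_1^\pm,\dots,y_{n-1}^\pm]\otimes\Hom(E,E').
\]
The degree $d$ locus of $N$ is $It^{de_n}I$, so $\Xi(P_d)=j_!\Delta_{de_n}$.

Left and right convolution with $\Delta_{e_n}$ are computed by the two maps
\[
(c,g)\mapsto\begin{pmatrix}1_{n-1}&0\\tc&t\end{pmatrix}g,\qquad
(c,g)\mapsto g\begin{pmatrix}1_{n-1}&c\\0&t\end{pmatrix}.
\]
The upper left block of $g\in N$ is invertible, so both are isomorphisms $\CC^{n-1}\times N\to N\cap\{a_n=0\}$. Both multiply the last coordinate of $\chi$ by $t$ and fix the others. We get natural isomorphisms
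\[
\Delta_{e_n}*\Xi(E)\simeq\Xi(tE)\simeq\Xi(E)*\Delta_{e_n}.
\]
For $E=P_d$ these preserve the distinguished generators of the stalks at the base points, and are determined by that property. So for $d=0$ they are the unit constraints, and for $d=1$ they give the same isomorphism $\Delta_{e_n}*\Delta_{e_n}\simeq\Delta_{2e_n}$.

Let $x$ be adjoint to $\Xi(x_0):j_!W\to j_!\one$. Then $x^d$ is adjoint to $\Xi(x_0\circ tx_0\circ\dots\circ t^{d-1}x_0)$, which proves (1). Both $W*\Xi(x_0)$ and $\Xi(x_0)*W$ equal $\Xi(tx_0)[-2]$, with no signs because all shifts are even. By adjunction, this is (2).
\end{proof}

\subsection{The spectral category}\label{sec:spectral}
The map $\cL(V/\sG)\to\sC$ is affine, with algebra of functions the Koszul complex
\[
\cB=\bigoplus_{d\geq0}\cB_d,\qquad\cB_d=\Sym^d\bigl[V^*\otimes\cO\xrightarrow{g-1}V^*\otimes\cO\bigr].
\]
Its base change to $\sZ$ is the projection $\pi:\cL Y\to\sZ$. The bimodule functor $\pi^*:\IndCoh(\sZ)\to\IndCoh(\cL Y)$ has right adjoint $\pi_*$, and the associated monad is tensor product with $\cB$. The induced bimodule functor
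\[
\Psi:\IndCoh(\cL Y)\to\Mod_\cB(\IndCoh(\sZ))
\]
is fully faithful on $\Coh(\cL Y)$. Indeed, $\IndCoh$ and $\QCoh$ have the same bounded-below objects, tensor product with $\cB$ preserves these, and the corresponding functor for $\QCoh$ is an equivalence.

Let $Y_r\subset Y$ be the smooth closed substack $\{F=F',\ v\in F_r\}$, and let $\cJ_r\in\Coh(\cL Y)$ be the pushforward of $\cO_{\cL Y_r}$.

\begin{lemma}\label{lem:type}
\begin{enumerate}
\item The degree $d$ component of $\pi_*\cJ_r$ is a sheaf of type $(r,d)$. In particular, $p^*\cB_d$ has type $(n,d)$.
\item The derived restriction to $\sT/\sT$ of a sheaf of type $(r,d)$ on $\tC$ is $\bigoplus_{\lambda\in\Sigma(r,d)}R_\lambda$, with $R_\lambda$ in weight $\lambda$.
\item A surjection between sheaves of the same type on $\tC$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The component in (1) is $\Sym^d[F_r^*\xrightarrow{g-1}F_r^*]$. The flag filters it, with graded pieces $\bigotimes_i\Sym^{\lambda_i}[\cO(e_i)\xrightarrow{y_i-1}\cO(e_i)]=\cE_\lambda$. For (2), each $\cE_\lambda$ restricts to $R_\lambda$, and the filtration splits because the weights are distinct.

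In (3), the restriction to $\sT$ is a surjection between isomorphic finitely generated $R$-modules, hence an isomorphism. So the support of the kernel misses $\sT$. The closure of every conjugacy class of $\sB$ meets $\sT$, so this support is empty.
\end{proof}

The classification of orbits in the next proof is well known; see \cite{MWZ}.

\begin{proposition}\label{prop:Bgen}
The objects $\cJ_0,\dots,\cJ_n$ generate the bimodule $\Coh(\cL Y)$.
\end{proposition}

\begin{proof}
Let $\fo$ be the orbit of $(F,F',v)$. Choose a basis of $V$ adapted to both flags, so that they give total orders $<$ and $<'$ on the basis. The algebra $\mathfrak a$ of endomorphisms preserving both flags contains the diagonal matrices. Hence $\mathfrak av$ is spanned by a subset $P$ of the basis, and $\mathfrak a^\times v$ is open and dense in it. In particular there are finitely many orbits. Put $r=|P|$.

Define a third order by listing first $P$ and then its complement, each in the order $<$. The corresponding flag $F''$ has $F''_r=\mathfrak av$. If the third order disagrees with $<$ on a pair $b<b'$, then $b\notin P$ and $b'\in P$. In that case $b'<'b$, since otherwise $\mathfrak a$ would contain the matrix unit sending $b'$ to $b$. Therefore the relative positions $w$ of $(F,F'')$ and $w'$ of $(F'',F')$ satisfy $\ell(ww')=\ell(w)+\ell(w')$.

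Choose reduced words for $w$ and $w'$. Let $X_\fo$ be the quotient by $\sG$ of the variety of Bott--Samelson chains of flags for the concatenated word, equipped with a vector in the $r$th step of the flag where the two words meet. It is smooth, and remembering the end flags and the vector gives a proper map $f:X_\fo\to Y$. Since the concatenated word is reduced, $f$ has image $\overline\fo$, and over $Y^\circ=Y\setminus(\overline\fo\setminus\fo)$ it is the closed embedding of $\fo$. As $\cL$ preserves fiber products, base change gives
\[
(\cL f)_*\cO\simeq\cK_w*\cJ_r*\cK_{w'},
\]
where $\cK_w,\cK_{w'}\in\Coh(\sZ)$ are the pushforwards of the structure sheaves of the loop spaces of the two Bott--Samelson stacks.

Let $H\subset\sB$ be the stabilizer of a point of $\fo$. The reduced preimage of $\fo$ in $\cL Y^\circ$ is $\cL\fo=H/H$. The category $\Coh(H/H)=\Perf(H/H)$ is thickly generated by the irreducible representations of $H$, and these are restrictions of characters of $\sB$. So the objects $W_\lambda*(\cL f)_*\cO$ are supported over $\overline\fo$, and their restrictions generate the coherent complexes on $\cL Y^\circ$ supported over $\fo$. Induction on closed unions of orbits completes the proof.
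\end{proof}

\subsection{Identifying the monad}\label{sec:monad}
The bimodule functor $\cT$ is the sum of its homogeneous components $\cT_d$, and $\cT_d(\one)=A_d$ is compact by Proposition \ref{prop:filtration}. By Theorem \ref{thm:center}, we may regard $\cT_d$ as a coherent complex on $\cL\sC$. Put $\cA_d=q_*\cT_d$. Then $p^*\cA_d=\mathrm{pr}_{1*}A_d$ is a sheaf of type $(n,d)$.

\begin{proposition}\label{prop:monad}
After composing the Hecke equivalence with a suitable power of $\alpha$, there is an isomorphism $\cT\simeq\epsilon_*\cB$ of algebras in bimodule endofunctors of $\cH$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\cA_d$ is a sheaf, with no nonzero sections supported on the irregular locus of $\sG$.}
Since $p$ is surjective, Nakayama's lemma shows that $\cA_d$ has no cohomology in positive degrees. Since $\cO_\sC$ is a summand of $p_*\cO$, the complex $\cA_d$ is a summand of $p_*p^*\cA_d$, and so has none in negative degrees. The second assertion also follows from this, because each $\cE_\lambda$ is a line bundle on an irreducible subvariety of $\sB$ containing regular unipotent elements. As $q$ is affine, $\cT_d$ is a sheaf too.

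\smallskip
\emph{Step 2: $\cA_1\simeq\cB_1$.}
Let $D\subset\sG$ be the irreducible hypersurface $\det(g-1)=0$. Its subset $D^{\mathrm{reg}}$ of regular elements is smooth, since $g-1$ has corank one there. The irregular locus has codimension three in $\sG$, so the complement of $D^{\mathrm{reg}}$ has codimension at least two in $D$, and $D$ is normal.

The derived fibers of $\cA_1$ can be computed after pullback by $p$, so they lie in degrees $-1$ and $0$. Moreover $p$ is \'etale over the regular semisimple locus. Hence $\cA_1$ has projective dimension one, has support $D$, and has length one at the generic point of $D$. It is therefore a Cohen--Macaulay, and so reflexive, sheaf of rank one on $D$. The same holds for $\cB_1$.

On $D^{\mathrm{reg}}$ both are equivariant line bundles; let $\cN$ be their ratio. By Lemma \ref{lem:type}(2), the centralizer of a regular semisimple element acts trivially on $\cN$. The group scheme of regular centralizers is smooth, so all centralizers act trivially. The characteristic polynomial exhibits $D^{\mathrm{reg}}/\sG$ as a gerbe over the space of monic polynomials $f$ of degree $n$ with $f(1)=0$ and $f(0)\neq0$. So $\cN$ descends to this space, which is open in an affine space. Thus $\cN$ is equivariantly trivial, and the resulting isomorphism extends over $D$ by reflexivity.

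\smallskip
\emph{Step 3: multiplication $H^0(\cA_1^{\otimes d})\to\cA_d$ is surjective for $d\geq1$.}
The support of the cokernel is closed and conjugation-invariant, so it suffices to check surjectivity on ordinary fibers at points $\tau\in\sT$. By Lemma \ref{lem:type}(2), the fiber of $\cA_d$ has the $\sT$-character of $\Sym^d(V^\tau)^*$. It is therefore zero or an irreducible representation of the centralizer of $\tau$. In the latter case we may conjugate so that $y_n(\tau)=1$, and we need only show that multiplication is nonzero at $\tau$.

By Proposition \ref{prop:filtration} and Lemma \ref{lem:type}(2), the map $\cO(de_n)\to\cE_{de_n}\subset p^*\cA_d$ is nonzero at $\tau$. By Lemma \ref{lem:x}(1), it is an $R$-multiple of $x^d$. So $x^d$ is nonzero at $\tau$, and it factors through multiplication.

\smallskip
\emph{Step 4: after twisting by a power of $\alpha$, we have $\cT_1=\epsilon_*\cA_1$.}
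The sheaf $\cT_1$ amounts to an action on $\cA_1$ of the functions of $h$. By Step 2, the sheaf of endomorphisms of $\cA_1$ is $\cO_D$. So $\cT_1$ is pushed forward from the graph of a conjugation-equivariant morphism $h:D\to\sG$. We must arrange that $h=1$.

By equivariance, $h(g)$ commutes with the centralizer of $g$. Hence $h$ maps $\sT'=\{y_n=1\}\subset\sT$ into $\sT$. The coordinates $h_i=y_i\circ h$ are units on $\sT'$, and $h_i=h_n$ wherever $y_i=1$.

Over the regular semisimple locus, the diagonal is open in $\sZ$. There both $W_\mu*A_1$ and $A_1*W_\mu$ are identified with $\cO(\mu)\otimes p^*\cA_1$, and the half-braiding is multiplication by $\mu(h)^{\pm1}$. For $\mu=e_n$, this identification matches $W*x$ with $x*W$, because the symmetry of the square of a line bundle is trivial. By Step 3, $x$ is nonzero along $\sT'$. So Lemma \ref{lem:x}(2) forces $h_n=1$.

A unit on a torus is a constant times a monomial. For $i<n$, the unit $h_i$ equals $1$ where $y_i=1$, so it is a power of $y_i$. By equivariance under permutations, the exponent $k$ does not depend on $i$. Conjugates of $\sT'$ are dense in $D$, so $h(g)=g^k$.

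If $n=1$ we are done. Otherwise take $\mu=e_1-e_n$, so that $\mu(h)=y_1^k$ on $\sT'$. Here $W_\mu$ has degree $0$ and $A_1$ has degree $1$. By \eqref{eq:alpha}, twisting by $\alpha$ multiplies their half-braiding by $y^{\pm\mu}$, and hence changes $k$ by one. We choose the power of $\alpha$ for which $k=0$.

\smallskip
\emph{Step 5: the algebra structure.}
By Steps 3 and 4, $\cT_d$ is a quotient of $\epsilon_*H^0(\cA_1^{\otimes d})$. So $\cT_d=\epsilon_*\cA_d$ for all $d$. Put $\cA=\bigoplus\cA_d$. Since $\epsilon$ is a closed embedding, $\epsilon_*$ induces an equivalence on the space of maps from a connective complex to a sheaf. Applied to the maps $\cA^{\otimes i}\to\cA$ for all $i$, this shows that the associative algebra structure of $\cT$ comes, with all its coherences, from one on $\cA$. Thus $\cA$ is an ordinary sheaf of graded algebras, generated by $\cA_1$.

On the regular locus $\cA_1$ is locally generated by one element, so $\cA$ is commutative there. By Step 1 it is commutative everywhere. As $H^0\cB$ is the ordinary symmetric algebra of $\cB_1$, Step 2 gives a map of algebras $\cB\to H^0\cB\twoheadrightarrow\cA$. Its pullback by $p$ is an isomorphism by Lemma \ref{lem:type}(1) and (3). Since $p^*$ is conservative on coherent complexes, $\cB\simeq\cA$.
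\end{proof}

\subsection{Constructing the equivalence}\label{sec:equivalence}
Proposition \ref{prop:monad} identifies the targets of $\Phi$ and $\Psi$ as bimodule categories.

\begin{lemma}\label{lem:match}
For $0\leq r\leq n$ we have $\Phi(J_r)\simeq\Psi(\cJ_r)$.
\end{lemma}

\begin{proof}
For $r=n$, both are the free module on the unit, namely the sheaf $p^*\cB$ on the diagonal. By Proposition \ref{prop:filtration}, $\Phi(J_r)$ is a quotient module of $p^*\cB$. By Lemma \ref{lem:type}(1), $\Psi(\cJ_r)$ is a sheaf, so it is the quotient of $p^*\cB$ by the ideal generated by the image of $F_r^\perp\subset V^*\otimes\cO$.

This image in $p^*\cB_1$ is supported on $\bigcup_{i>r}\{y_i=1\}$. A sheaf of type $(r,1)$ has no nonzero subsheaf supported there. Hence $p^*\cB\to\Phi(J_r)$ factors through a surjection of modules $\Psi(\cJ_r)\to\Phi(J_r)$. In degree $d$ both sides have type $(r,d)$, so it is an isomorphism by Lemma \ref{lem:type}(3).
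\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:ff} and \S\ref{sec:spectral}, we have fully faithful $\cH^c$-bimodule functors
\[
\cM^c\xrightarrow{\ \Phi\ }\Mod_\cB(\IndCoh(\sZ))\xleftarrow{\ \Psi\ }\Coh(\cL Y)
\]
with idempotent-complete sources. By Propositions \ref{prop:Agen} and \ref{prop:Bgen}, their images are the sub-bimodules generated by the $\Phi(J_r)$ and by the $\Psi(\cJ_r)$. These agree by Lemma \ref{lem:match}. The ind-completion of $\Psi^{-1}\Phi$ is the required equivalence.
\end{proof}

\section{Proofs of Theorem \ref{thm:B} and Corollary \ref{cor:C}}

Fix $m<n$, and put $\omega=(0^m,1^{n-m})$. We exhibit the rectangular category as a quotient of the square one, and then describe the kernel on both sides of Theorem \ref{thm:A} using convolution with $W_\omega$.

\subsection{The automorphic quotient}
Let $\rho:M\to M_{m,n}$ forget the last $n-m$ rows, and let $i$ be its zero section. The functors $\rho_![2n(n-m)b]$ on sheaves on $M_a^b$ commute with the transition functors. They define a functor
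\[
\rho_!:\cM\to\Sh_\cS(\fL M_{m,n}).
\]
By base change it commutes with right convolution, up to the shift stated in Theorem \ref{thm:B}. This shift is the change in the relative dimension of the lattice in the last $n-m$ rows.

For $u\in(M_{m,n})_a^b$, the orbit of $i(u)$ is a vector bundle over the orbit of $u$, with fiber $tM_{n-m,m}(O)\cdot u$. So every standard object of the target is, up to shift, the image of a standard object. More generally, $\rho_!$ preserves compactness: at each finite level its right adjoint is the continuous functor obtained from $\rho^!$ by averaging over a unipotent group.

\begin{proposition}\label{prop:quotient}
The functor $\rho_!$ identifies $\Sh_\cS(\fL M_{m,n})$ with $\Ind(\cM^c/\cM^c_0)$, where $\cM_0^c$ consists of the objects $E'$ such that, for every $E\in\cM^c$,
\begin{equation}\label{eq:kernel}
\Hom(W_{d\omega}*E,E')=0\quad\text{for all }d\gg0 .
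\end{equation}
\end{proposition}

\begin{proof}
For $d\geq0$, the object $W_{d\omega}$ is a shift of $\Delta_{d\omega}$. The group $U_{d\omega}$ adds multiples of the first $m$ rows to the others, so it preserves $\rho$, as does $t^{d\omega}$. Hence a suitable shift $E_d$ of $W_{d\omega}*E$ satisfies $\rho_!E_d\simeq\rho_!E$. We claim that if $E,E'$ are compact sheaves on $M_a^b$ and $d\geq b-a$, then
\begin{equation}\label{eq:stable}
\rho_!:\Hom(E_d,E')\xrightarrow{\ \sim\ }\Hom(\rho_!E_d,\rho_!E').
\end{equation}

Work on $M_a^{b'}$ with $b'\gg b$, and let $E''$ be the cone of the unit $E'\to\rho^!\rho_!E'$. The sheaf $E'$ is conic for scaling of the last $n-m$ rows. So $i^!E'\simeq\rho_!E'$ by \cite[Proposition 3.7.5]{KS}, that is, $i^!E''=0$.

Let $N$ be the subspace of matrices whose last $n-m$ rows have entries in $t^bO$. The sheaf $E''$ is invariant under translation by $N\cap\ker\rho$, so its $!$-restriction to $N$ vanishes. As $t^{d\omega}E$ is supported on $N$, we get $\Hom(t^{d\omega}E,E'')=0$. Finally $E''$ is $U_{d\omega}$-equivariant, so $\Hom(E_d,E'')=0$ by \eqref{eq:average}. This proves \eqref{eq:stable}.

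It follows that $\cM_0^c$ is the kernel of $\rho_!$ on $\cM^c$; for the inclusion into the kernel, take $E=E'$. Given $\phi:\rho_!E\to\rho_!E'$, use \eqref{eq:stable} to lift an isomorphism $\iota:\rho_!E_d\to\rho_!E$ to a map $E_d\to E$, and to lift $\phi\iota$ to a map $E_d\to E'$. The cone of the first map lies in $\cM_0^c$, so the two lifts represent $\phi$ in $\cM^c/\cM_0^c$. The induced exact functor on this quotient is thus full and has zero kernel, hence is fully faithful. Its image contains the standard objects, which are compact generators.
\end{proof}

\subsection{The spectral quotient}
Put $\cD=\cO(-\omega)=\det(V/F_m)$. Under Theorem \ref{thm:A}, condition \eqref{eq:kernel} becomes the vanishing of $\Hom(E,E'\otimes\cD^d)$ for $d\gg0$. This is an instability condition on singular support, of the kind which appears for hypertoric varieties in \cite{GH2}.

\begin{proposition}\label{prop:unstable}
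An object $E'\in\Coh(\cL Y)$ has singular support in $\{\sigma_m=0\}$ if and only if, for every $E\in\Coh(\cL Y)$, we have $\Hom(E,E'\otimes\cD^d)=0$ for all $d\gg0$.
\end{proposition}

\begin{proof}
Write $\Sing(\cL Y)=S/\sG$. Here $S$ is closed in $\Fl^2\times S_0$, where $S_0$ is the affine variety of all tuples $(g,v,\eta,\eta',\xi)$. Let $\phi:S\to\mathrm{Gr}(m,V)\times S_0$ be the projective map remembering $F_m$. The line bundle $\cD$ is ample on its target.

By Gulliksen's finiteness theorem \cite[\S4.1]{AG}, the sum $\cG=\bigoplus_k\mathcal{E}xt^k(E,E')$ is an equivariant coherent sheaf on $S$. Its support lies in the singular support of $E'$, with equality if $E=E'$. There is a local-to-global spectral sequence from $H^*(S,\cG\otimes\cD^d)^\sG$ to the cohomology of $\Hom(E,E'\otimes\cD^d)$. For $d\gg0$, Serre vanishing gives
\begin{equation}\label{eq:serre}
H^k(S,\cG\otimes\cD^d)^\sG=H^0(R^k\phi_*\cG\otimes\cD^d)^\sG .
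\end{equation}
The sum over $d\geq0$ of the right-hand sides is a finitely generated module over the finitely generated ring $\bigoplus_dH^0(\mathrm{Gr}(m,V)\times S_0,\cD^d)^\sG$.

We claim that the elements of positive degree in this ring vanish on $\phi(\{\sigma_m=0\})$. At a point with $\sigma_m=0$, the subspace $V'=\CC[\eta]v$ does not surject onto $V/F_m$. It is stable under $g$, under $\eta$, and under $\eta'=-\eta-v\otimes\xi$. Let $z\in\CC^\times$ act by $1$ on $V'$ and by $z^{-1}$ on a complement. As $z\to0$, our point of $S_0$ has a limit. Meanwhile a generator of $\det(V/F_m)^*\subset\bigwedge^{n-m}V^*$ tends to zero, since it vanishes on $\bigwedge^{n-m}V'$. This proves the claim.

If $\sigma_m$ vanishes on the singular support of $E'$, the invariants of positive degree therefore act nilpotently on our module. So \eqref{eq:serre} vanishes for $d\gg0$, and so does $\Hom(E,E'\otimes\cD^d)$.

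Conversely, suppose that $\sigma_m\neq0$ at a point of the singular support of $E'$, and form $\cG$ with $E=E'$. Choose an equivariant ample line bundle $\cP$ on $\Fl^2$ such that $\cG\otimes\cP$ is globally generated and has no higher direct images under $\phi$. For a suitable finite-dimensional representation $Q$, the sheaf $\cG\otimes\cP\otimes Q$ has an invariant section with nonzero germ at the given point. Its product with $\sigma_m^d$ is nonzero for every $d$. Now take $E=E'\otimes\cP^{-1}\otimes Q^*$. For $d\gg0$ its spectral sequence is concentrated in $H^0$ by \eqref{eq:serre}, so $\Hom(E,E'\otimes\cD^d)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The case $m=n$ is Theorem \ref{thm:A}. For $m<n$, combine that theorem with Propositions \ref{prop:quotient} and \ref{prop:unstable}. If $m=n-1$, then $\sigma_m$ is the image of $v$ in $V/F_{n-1}$, so the quotient is restriction to the loop space of the open substack $\{v\notin F_{n-1}\}\subset Y$. The group $\sG$ acts transitively on pairs $(F,v)$ with $v\notin F_{n-1}$, with stabilizer $B_{n-1}$. So this substack is $B_{n-1}\backslash GL_n/B_n$.
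\end{proof}

\subsection{The trace}
\begin{proof}[Proof of Corollary \ref{cor:C}]
The map $X\to Y$ built in the proof of Proposition \ref{prop:Bgen} is a proper surjection of smooth stacks. By \cite[Theorem 1.2.12]{BNP}, the trace of $\IndCoh(X\times_YX)$ is $\IndCoh_\Lambda(\cL Y)$. Here $\Lambda$ consists of the points of $\Sing(\cL Y)$ whose covector pulls back to zero at some point of $X$ above the base point.

A covector on $Y$ at a point of $\fo$ is conormal to $\fo$, and near that point $X_\fo\to Y$ is the embedding of $\fo$. Hence $\Lambda=\Sing(\cL Y)$, and the result follows from Theorem \ref{thm:A}.
\end{proof}

\end{document}
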